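\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[The existence problem for holomorphic vector bundles]
{Undecidability of the existence problem for holomorphic vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Which topological vector bundles on a compact complex manifold carry a
holomorphic structure? Explicit answers are known for projective surfaces and
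threefolds, and for many non-projective surfaces; in rank 2 on a non-K\"ahler
elliptic surface, the answer is a lower bound for the discriminant. We show that
no effective criterion exists in general. We construct a non-K\"ahler elliptic
fourfold on which no algorithm decides whether two given classes are the Chern
classes of a holomorphic rank-2 bundle. We also construct a compact K\"ahler
manifold, and a smooth complete algebraic variety, on which no algorithm decides
whether a topological bundle of a certain fixed rank has a holomorphic
structure. In each of the three settings, every recursively enumerable set of
integers occurs as the answer to the existence problem along an arithmetic
progression.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns holomorphic vector bundles on non-projective compact complex
manifolds. The \emph{existence problem} on such a manifold asks for a
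description of the topological complex vector bundles that carry a holomorphic
structure or, in its numerical form, of the Chern classes of holomorphic bundles
of a given rank.

On a projective surface, the only condition in rank at least 2 is that $c_1$ be
algebraic \cite{Schw}. On a projective threefold, it again suffices that the
Chern classes of the topological bundle be algebraic \cite{AR,BaP}. On a
non-projective surface, the discriminant must also be non-negative \cite{BaL}.
Exact conditions have been found for primary Kodaira surfaces \cite{ABT}, for
tori \cite{To,KY}, and for K3 surfaces in rank 2 and the known surfaces of class
VII \cite{TT}. Br\^{\i}nz\u{a}nescu and Moraru \cite{BM} treated rank-2 bundles
on non-K\"ahler elliptic surfaces by means of spectral covers, and proposed to
extend their method to other non-K\"ahler elliptic and torus fibrations. In
higher dimension, there are structure theorems for bundles on principal elliptic
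fibrations \cite{Ve,BHT}, and obstructions on certain tori \cite{Vo}.

In this article, we show that the general problem has no algorithmic solution,
even on a single manifold. Let $R\subset\Z$ be any recursively enumerable set.
We construct the following examples.
\begin{itemize}
\item A non-K\"ahler fourfold $X$, which is an elliptic fibre bundle over a
projective threefold, and classes $c_1\in H^2(X,\Z)$, $u,v\in H^4(X,\Z)$, such
that a holomorphic rank-2 bundle with Chern classes $(c_1,u+nv)$ exists if and
only if $n\in R$ (Theorem \ref{fourfold}).
\item A compact K\"ahler manifold, and a smooth complete variety defined over a
number field, each with topological bundles $V_n$ of constant rank whose
$K$-theory classes form an arithmetic progression, such that $V_n$ has a
holomorphic structure if and only if $n\in R$ (Theorem \ref{kahler}).
\end{itemize}
Taking $R$ non-recursive gives undecidability. The first example also yields a
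sixfold on which the numerical problem is undecidable in each rank $r\geq2$
(Corollary \ref{ranks}).

Both proofs start from the negative solution of Hilbert's tenth problem
\cite{Ma}. It has been used before to prove undecidability in homotopy theory
\cite{CKMVW} and, through equations between characteristic classes, in immersion
theory \cite{MW}; see \cite{Po} for a survey. For a sum of line bundles,
prescribing the Chern classes is visibly a Diophantine problem. The difficulty
is to exclude all other bundles, including the unstable and the non-filtrable
ones. We do so by prescribing torsion classes that force every holomorphic
structure to split.

The paper has three further sections. In the first of them, we express
Diophantine systems in terms of the square of the first Chern class of a line
bundle on an elliptic fourfold. The next one contains the splitting results. On
the fourfold, these come from the spectral construction of \cite{BH,BM,BHT}. For
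the other examples, they come from the flatness of semistable bundles with
vanishing Chern classes, which was applied to tori in \cite{Vo}. The existence
theorems are proved in the last section.

Our methods leave two cases open. We do not know whether undecidability already
occurs in dimension three, or whether it occurs for bundles of small rank on
projective manifolds.

\section{Line bundles}

\subsection{Diophantine systems}
Fix a recursively enumerable set $R\subset\Z$. By the theorem of Davis, Putnam,
Robinson and Matiyasevich \cite{Ma}, there is an integer polynomial $f$ such
that $n\in R$ if and only if $f(n,t)=0$ for some integer vector $t$. Introduce
an unknown for each intermediate sum and product, and use
$2tt'=(t+t')^2-t^2-t'^2$. This gives a finite system $(D_n)$ of linear
equations, with fixed integer coefficients, in
\[1,\quad n,\quad t_1,\dots,t_k,\quad t_1^2,\dots,t_k^2,\]
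which has an integer solution if and only if $n\in R$. We need two normal forms
for it. Put $\kappa_1=-16n$, $\kappa_2=-16$, and $\kappa_j=0$ for $j\geq3$.

\begin{lemma}\label{systemA}
There are an integer $m\geq2$ and subsets $I_1,\dots,I_s$ of
$\{1,\dots,m\}\times\{1,2,3\}$, each containing at most one element $(j,i)$ for
every $j$, such that the system
\[
(A_n)\qquad \sum_{\alpha\in I_l}x_\alpha=0\quad(1\leq l\leq s),\qquad
x_{j1}^2+x_{j2}^2-x_{j3}^2=\kappa_j\quad(1\leq j\leq m)
\]
has a solution in even integers if $n\in R$, and no integer solution if
$n\notin R$.
\end{lemma}

\begin{proof}
We first allow arbitrary homogeneous linear equations. Take $k+2$ triples,
subject to the quadratic equations above and to
\[x_{11}=x_{21}=x_{22}=0,\qquad x_{j3}-x_{j2}=x_{23}\quad\text{for all }j.\]
Then $x_{23}=\pm4$, and after changing all signs we may assume $x_{23}=4$. The
first triple is then $(0,2n-2,2n+2)$. For $j\geq3$, we have
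$x_{j1}^2=8(x_{j2}+2)$, so the possible integer triples are exactly
\[(4t,\;2t^2-2,\;2t^2+2),\qquad t\in\Z.\]
All entries are even. If $t_1,\dots,t_k$ are the parameters of these triples,
then $4$, $4n$, $4t_i$ and $4t_i^2$ are linear forms in $x$. Hence $(D_n)$
becomes a set of homogeneous linear equations in $x$.

Now add further triples, whose first entries serve as new unknowns. Equations of
the form $x+x'=0$ turn these into as many copies of the $\pm x_\alpha$ as we
wish. Each of the previous linear equations can then be replaced by the
vanishing of a sum of new unknowns from distinct triples. The new quadratic
equations impose no restriction, since $(x',0,x')$ satisfies them.
\end{proof}

\begin{lemma}\label{systemB}
There is a finite system $(B_n)$ in unknowns $a_1,\dots,a_m$, with $m\geq5$,
which has a solution in $16\Z^m$ if $n\in R$ and no integer solution if
$n\notin R$, and whose equations are of the two types
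\[\sum_i d_ia_i=e+e'n,\qquad\quad a_ia_j+a_ja_l+a_la_i=0.\]
Here $d_i\geq0$, $e$, $e'$ are fixed integers, and $i,j,l$ are distinct.
\end{lemma}

\begin{proof}
Enlarge $(D_n)$ so that the square and the fourth power of each original unknown
are also unknowns. To each unknown $t$ of the enlarged system, attach three
unknowns $a,a',a''$ with
\[a+a'=16,\qquad aa'+a'a''+a''a=0.\]
The solutions are $(16t,\,16-16t,\,16t^2-16t)$. Thus $(D_n)$ becomes a linear
system in these unknowns. We remove negative coefficients by adjoining the
negatives of the unknowns, and add idle unknowns to ensure $m\geq5$.

An integer solution of $(D_n)$ gives a solution in $16\Z^m$. Conversely, an
integer solution of $(B_n)$ gives a rational solution of $(D_n)$ in which each
original unknown satisfies $16t^8\in\Z$, and is therefore an integer.
\end{proof}

\subsection{A projective threefold}
We use the data of Lemma \ref{systemA}, and set $I_0=\emptyset$. Let $B$ be an
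elliptic curve and $Y_0=B\times\PP^1\times\PP^1$. In pairwise distinct fibres of
$Y_0\to B$, we mark the following objects:
\begin{itemize}
\item for each $j=1,\dots,m$, in one fibre, the points $p_{j1}=(1,0)$,
$p_{j2}=(0,1)$, $p_{j3}=(0,0)$ and the lines $\delta_{j1}=\PP^1\times\{0\}$,
$\delta_{j2}=\{0\}\times\PP^1$;
\item in two further fibres, a line $\delta_{01}=\PP^1\times\{0\}$ and a line
$\delta_{02}=\{0\}\times\PP^1$, respectively;
\item for each $l=0,\dots,s$, in a further fibre, the point $p'_l=(0,0)$.
\end{itemize}
Let $Y_1$ be the blow-up of all the points $p_\alpha$ and $p'_l$, with
exceptional planes $\Pi_\alpha$ and $\Pi'_l$. The strict transforms of the
marked lines are disjoint. We still denote them by $\delta_k$, where $k=(j,i)$.

Next, choose maps $(\varphi_l,\psi_l):B\to\PP^1\times\PP^1$, for
$0\leq l\leq s$, all of the same bidegree, with the following properties. The
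$l$-th graph passes through $p'_l$ and through the $p_\alpha$ with
$\alpha\in I_l$, and it misses the marked points and lines in all other fibres.
Two graphs meet only at marked points, and have different tangents there. Such
maps exist because, by Riemann--Roch, there are meromorphic functions on $B$ of
any large degree with prescribed 1-jets at finitely many points. One first
chooses the $\varphi_l$, with distinct derivatives over the marked fibres. One
then chooses the $\psi_l$, with distinct values at the finitely many other
points where two of the $\varphi_l$ agree.

The strict transforms $\gamma_l\subset Y_1$ of the graphs are disjoint from each
other and from the $\delta_k$. Let $Y$ be the blow-up of $Y_1$ along all the
$\gamma_l$ and $\delta_k$, with exceptional divisors $\Gamma_l$ and $\Delta_k$.

\begin{notation}
A class on $Y_0$ or $Y_1$ and its pullback to $Y$ are denoted by the same
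symbol. We set $\Gamma=\sum_l\Gamma_l$ and
\[U_j=\Pi_{j1}+\Pi_{j2}-\Pi_{j3},\qquad
c(n)=\Gamma^2-\sum_{j=1}^m\kappa_j\Pi_{j3}^2\in H^4(Y,\Z).\]
The classes $U_j$, $\Pi'_l$ and $\Gamma_l$ are called the \emph{test classes}.
\end{notation}

Every $D\in H^2(Y,\Q)$ has a unique expression
\begin{equation}\label{D}
D=D_0+\sum x_\alpha\Pi_\alpha+\sum y_l\Pi'_l+\sum z_l\Gamma_l+\sum w_k\Delta_k,
\qquad D_0\in H^2(Y_0,\Q).
\end{equation}

\begin{lemma}\label{decode}
Suppose that the $x_\alpha$, $y_l$ and $z_l$ are integers, and that
$D^2\cdot U=c(n)\cdot U$ for every test class $U$. Then $x$ is a solution of
$(A_n)$.
\end{lemma}

\begin{proof}
For $A,A'\in H^2(Y_1,\Q)$, we have
\[A A'\Gamma_l=0,\qquad A\Gamma_l^2=-A\cdot\gamma_l,\qquad
\Gamma_l^3=-\deg N_{\gamma_l/Y_1},\]
and similarly for $\Delta_k$. Each exceptional plane has cube $1$.

The test class $\Pi'_l$ gives $y_l^2-z_l^2=-1$, so $y_l=0$ and $z_l=\pm1$. The
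test class $\Gamma_l$ then gives
\[D_0\cdot\gamma_l+\sum_{\alpha\in I_l}x_\alpha=0.\]
The first term is independent of $l$, since the graphs are homologous in $Y_0$,
and it vanishes because $I_0=\emptyset$. This proves the linear equations.
Finally, $U_j\cdot\delta_k=0$ for all $k$, so that
\[D^2U_j=x_{j1}^2+x_{j2}^2-x_{j3}^2-\sum_lU_j\cdot\gamma_l,\qquad
c(n)U_j=\kappa_j-\sum_lU_j\cdot\gamma_l.\]
The quadratic equations follow.
\end{proof}

\subsection{A non-K\"ahler elliptic fourfold}\label{sec:X}
A solution of $(A_n)$ need not give $D^2=c(n)$ in $H^4(Y,\Z)$. We now construct
an elliptic bundle on which the discrepancy disappears.

Let $g:Y'\to Y$ be the double cover induced by a connected \'etale double cover
$B'\to B$, and let $\iota$ be its involution. Choose a point of $B'$ over the
base point of each marked fibre. This singles out one of the two lifts of each
$\Delta_k$ and $\Pi_\alpha$, which we denote by $\Delta_k^+$ and $\Pi_\alpha^+$.
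Set
\[M=\cO_{Y'}\Big(\sum_k(\Delta_k^+-\iota\Delta_k^+)\Big),\qquad \omega=c_1(M).\]
Let $M^\times$ be the complement of the zero section in $M$. Since
$\iota^*M=M^{-1}$, inversion defines a free involution $\tilde\iota$ of
$M^\times$ over $\iota$. In the natural trivialisation away from the divisor, it
is $(y,t)\mapsto(\iota y,1/t)$. Let $\tau$ be multiplication by $2$, and define
\[\pi':X'=M^\times/\langle\tau\rangle\to Y',\qquad
\pi:X=M^\times/\langle\tau,\tilde\iota\rangle\to Y.\]
Both are holomorphic fibre bundles with fibre $T=\C^*/2^{\Z}$. The first is
principal, and $X'=X\times_YY'$. Over a fibre of $\Delta_k^+\to\delta_k$, the
bundle $M$ has degree $-1$. Hence $X'$ and $X$ contain Hopf surfaces, and are
not K\"ahler.

As a smooth bundle, $X'$ is the product of a circle with the circle bundle of
$M$. The Gysin sequence therefore gives, with integer or rational coefficients,
\begin{equation}\label{gysin}
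\ker\big(\pi'^*:H^*(Y')\to H^*(X')\big)=\omega\cdot H^*(Y').
\end{equation}

\begin{lemma}\label{kill}
(i) If $U$ is a test class, then $\omega\cdot g^*U=0$.

(ii) For $j\geq1$ and $i=1,2$, we have $\pi^*(\Pi_{ji}^2+\Pi_{j3}^2)=0$ in
$H^4(X,\Z)$.
\end{lemma}

\begin{proof}
The classes $U_j$ and $\Pi'_l$ have degree zero on every $\delta_k$, and
$\Gamma_l$ is disjoint from $\Delta_k$. So a test class restricts to zero on
each $\Delta_k$, which proves (i).

The transfer $g_*$ commutes with pullback. By \eqref{gysin}, it follows that
$\pi^*g_*(\omega A)=0$ for all $A\in H^2(Y',\Z)$. Let $\ell_k$ be the class of a
fibre of $\Delta_k\to\delta_k$. Taking $A=\Pi_{ji}^+$ gives $\pi^*\ell_{ji}=0$
for $j\geq1$ and $i=1,2$. Taking $A=\Delta_k^+$ shows that $\pi^*$ kills
\[\Delta_k^2=-[\delta_k]+(\deg N_{\delta_k/Y_1})\,\ell_k.\]
The normal bundles of $\delta_{01}$ and $\delta_{02}$ are trivial, so
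$\pi^*[\delta_k]=0$ for all $k$. Part (ii) now follows from the identity
$[\delta_{ji}]=[\delta_{0i}]+\Pi_{ji}^2+\Pi_{j3}^2$ in $H^4(Y_1,\Z)$.
\end{proof}

We close the section with some flat line bundles. For $\lambda\in\C^*$, let
$L_\lambda$ be the line bundle on $X'$ with constant automorphy factor
$\lambda$. Restriction to a fibre identifies $\Pic^0(T)$ with $\C^*/2^\Z$, and
$\tilde\iota^*L_\lambda\cong L_{1/\lambda}$. The character $\tau\mapsto-1$,
$\tilde\iota\mapsto1$ defines a line bundle $P$ of order two on $X$, whose
pullback to $X'$ is $L_{-1}$.

\section{Holomorphic vector bundles}

\subsection{The spectral cover of a rank-2 bundle}
We keep the notation of section \ref{sec:X}.

\begin{proposition}\label{split2}
Let $E$ be a holomorphic rank-2 bundle on $X$ with $c_1(E)=c_1(P)$ in
$H^2(X,\Z)$, whose rational second Chern class lies in $\pi^*H^4(Y,\Q)$. Then
its pullback $E'$ to $X'$ has a decomposition
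\[E'=(L_{\lambda_1}\otimes\pi'^*N_1)\oplus(L_{\lambda_2}\otimes\pi'^*N_2),
\qquad N_1,N_2\in\Pic(Y'),\]
in which each summand is invariant under $\tilde\iota$.
\end{proposition}

\begin{proof}
Consider the spectral set
\[\Sigma=\{(y,\lambda)\in Y'\times\C^*\;:\;
H^0(X'_y,E'\otimes L_\lambda^{-1})\neq0\}.\]
Since $E'$ has degree zero on the fibres, the derived direct image of the family
$E'\otimes L_\lambda^{-1}$ is represented, locally on $Y'\times\C^*$, by a
square matrix. The determinants of these matrices form a section of a line
bundle, whose zero set is $\Sigma$. The relative tangent bundle of $\pi'$ is
trivial. By Grothendieck--Riemann--Roch, the rational Chern class of this line
bundle on $Y'\times\{\lambda\}$ is therefore
\[-\pi'_*\,ch_2(E'\otimes L_\lambda^{-1})=\pi'_*c_2(E')=0.\]
A non-zero effective divisor on the projective manifold $Y'$ has non-zero class.
So each slice $Y'\times\{\lambda\}$ is either contained in $\Sigma$ or disjoint
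from it.

A rank-2 bundle on a non-K\"ahler elliptic surface is semistable on all but
finitely many fibres \cite[Proposition 3.2]{BM}. Applying this to a Hopf surface
in $X'$, we see that $\Sigma\neq Y'\times\C^*$. If $E'$ were unstable on a fibre
$X'_y$, then $\Sigma$ would contain $\{y\}\times\C^*$, and hence every slice.
Thus $E'$ is semistable on every fibre, and the set $\Theta\subset\C^*/2^\Z$ of
its Jordan--H\"older factors is independent of the fibre. As
$\tilde\iota^*E'\cong E'$, the set $\Theta$ is stable under inversion.

The same reasoning applies to a line bundle on $X$ with zero Chern class, and
shows that its restriction to a fibre has order at most two. These line bundles
form a divisible group, being a quotient of $H^1(X,\cO_X)$. They are therefore
trivial on the fibres. In particular, $\det E$ and $P$ agree on the fibres.

We can now write $\Theta=\{\lambda_1,\lambda_2\}$, with
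$\lambda_1\lambda_2=-1$ in $\C^*/2^\Z$. Then $\lambda_1^{-1}\neq\lambda_2$, so
$\lambda_1^{-1}=\lambda_1$ and $\lambda_2=-\lambda_1\neq\lambda_1$. On every
fibre, $E'$ is thus the direct sum of these two distinct line bundles. Choose
representatives $\lambda_i\in\C^*$. By Grauert's theorem, the sheaves
$N_i=\pi'_*(E'\otimes L_{\lambda_i}^{-1})$ are line bundles, and the evaluation
maps give the decomposition. Each summand is invariant because inversion fixes
the class of each $\lambda_i$.
\end{proof}

\subsection{Bundles with vanishing Chern classes}\label{sec:F}
For the K\"ahler and algebraic examples, the role of the elliptic fibre is
played by a power of a manifold $F$, which we choose in one of two ways.

\smallskip
\emph{The K\"ahler case.} Let $A,A'$ be very general 2-dimensional complex tori.
Then all powers of $A\times A'$ have trivial N\'eron--Severi group, and the dual
of $A'$ contains no curve. Let $t\in A'$ have order two, and let $F$ be the
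quotient of $A\times A'$ by the free involution $(x,y)\mapsto(-x,y+t)$. It is a
compact K\"ahler fourfold, and the torsion subgroup of $H^2(F,\Z)$ is
$(\Z/2)^4$.

\smallskip
\emph{The algebraic case.} We use the classical construction of non-projective
threefolds by flops (see \cite{Ko}). Let $\sigma$ act on each factor of
$(\PP^1)^4$ by $[u_i:v_i]\mapsto[u_i:-v_i]$. The invariant forms of degree
$(2,2,2,2)$ have no base point. A general one, which we may take over a number
field, defines a smooth simply connected threefold $Q$ on which $\sigma$ acts
freely.

Write this form as $au_1^2+bu_1v_1+cv_1^2$. Here $a,c$ are general invariant
forms of degree $(2,2,2)$, and $b$ is a general anti-invariant one. The
anti-invariant forms vanish simultaneously only at the fixed points of $\sigma$.
By Bertini's theorem, $a=b=c=0$ consists of $48$ reduced points, none of which
has a coordinate fixed by $\sigma$. These give $48$ lines in $Q$ in the
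direction of the first factor. Their normal bundle is the kernel of
$(u_1^2,u_1v_1,v_1^2):\cO^{3}\to\cO(2)$, that is, $\cO(-1)^{2}$. The four
directions give $192$ lines $C_\nu$ in all.

These lines are disjoint. Indeed, suppose that lines in the first two directions
meet at $p$. The third coordinate of $p$ is not fixed by $\sigma$, so invariant
forms restrict onto all forms of degree $(2,2)$ on the surface
$\PP^1\times\PP^1$ containing the two lines. Containing both lines thus imposes
five conditions on the form, while $p$ depends on only four parameters.

The lines in one direction are exactly the curves contracted by the
corresponding projection $Q\to(\PP^1)^3$, so their flop is projective. Let $Q^-$
be the compact manifold obtained by flopping all $192$ lines. It is glued from
$\sigma$-invariant Zariski open subsets of these four projective flops. Hence
$Q^-$ and $F=Q^-/\sigma$ are smooth complete varieties. We have $\pi_1(F)=\Z/2$
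and $H^1(Q^-,\cO)=0$.

\begin{lemma}\label{flop}
A holomorphic vector bundle $E$ on $Q^-$ whose rational Chern classes vanish is
trivial.
\end{lemma}

\begin{proof}
Let $H=\cO_Q(1,1,1,1)$, so that $H^3=48$ and $H\cdot C_\nu=1$. By the Lefschetz
theorem, every $D\in\Pic(Q)$ has the form $\cO(k_1,\dots,k_4)$, and
\begin{equation}\label{lines}
\sum_\nu D\cdot C_\nu=48\sum_i k_i=4\,D\cdot H^2.
\end{equation}
Let $p:\widehat Q\to Q$ be the blow-up of the lines, with exceptional divisors
$G_\nu$, and let $\rho:\widehat Q\to Q^-$ be the other contraction. Consider the
Harder--Narasimhan filtration $(E_j)$ of $\rho^*E$ with respect to $p^*H$. Let
$r_j$ be the rank of the torsion-free sheaf $E_j/E_{j-1}$, and write
\[c_1(E_j/E_{j-1})=p^*D_j+\sum_\nu a_{j\nu}G_\nu,\qquad
d_j=D_j\cdot H^2,\qquad a_j=\sum_\nu a_{j\nu}.\]
The slopes $\mu_j=d_j/r_j$ are strictly decreasing.

The bundle $\rho^*E$ is trivial on the fibres of $\rho|_{G_\nu}$, and $E_j$ is a
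subbundle outside a set of codimension two. So $\det E_j$ has non-positive
degree on a general such fibre. This fibre maps isomorphically onto $C_\nu$, and
$G_\nu$ has degree $-1$ on it. Hence
$\sum_{i\leq j}(D_i\cdot C_\nu-a_{i\nu})\leq0$. By \eqref{lines}, the partial
sums of the numbers $e_j=a_j-4d_j$ are non-negative. Their total is zero, since
$c_1(E)=0$. Summation by parts gives $\sum\mu_je_j\geq0$, and so
\[\sum_j\frac{a_j^2}{r_j}=\sum_j\frac{(4d_j+e_j)^2}{r_j}
\geq16\sum_j\frac{d_j^2}{r_j}.\]

Bogomolov's inequality $2\,ch_2\cdot H\leq c_1^2\cdot H/\mathrm{rk}$ holds for
torsion-free sheaves that are semistable with respect to a nef and big class $H$
\cite[Theorem 3.2]{La}. Combining it with the Hodge index theorem and the
Cauchy--Schwarz inequality, we get
\begin{align*}
0=2\,ch_2(\rho^*E)\cdot p^*H
&\leq\sum_j\frac1{r_j}\Big(D_j^2\cdot H-\sum_\nu a_{j\nu}^2\Big)\\
&\leq\sum_j\frac1{r_j}\Big(\frac{d_j^2}{48}-\frac{a_j^2}{192}\Big)
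\leq-\frac1{16}\sum_j\frac{d_j^2}{r_j}.
\end{align*}
All the $d_j$ vanish. The reflexive sheaf $E^+=(p_*\rho^*E)^{\vee\vee}$ on $Q$
is therefore semistable, with $c_1(E^+)=0$.

Let $S\in|H|$ be general and $\widehat S=p^{-1}(S)$. The direct image of
$\rho^*E|_{\widehat S}$ has finite colength in $E^+|_S$, and its first higher
direct image has finite length. So
$\chi(\rho^*E|_{\widehat S})\leq\chi(E^+|_S)$, which by Riemann--Roch means that
$ch_2(E^+)\cdot H\geq0$. Bogomolov's inequality forces equality. On a projective
threefold, a semistable reflexive sheaf with $c_1\cdot H^2=ch_2\cdot H=0$ is
locally free, and is a successive extension of unitary flat bundles
\cite[Theorem 2]{Si}. As $Q$ is simply connected, $E^+$ is trivial. Then $E$ is
trivial outside a set of codimension two, and hence trivial.
\end{proof}

From now on, $F$ is either of the two manifolds, and $\Phi=F^m$. The group
$\Pic^\tau(\Phi)$ of line bundles with torsion Chern class consists of unitary
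flat bundles. It contains no compact curve: its identity component is isogenous
to a power of the dual of $A'$ in the K\"ahler case, and is a point in the
algebraic case.

\begin{lemma}\label{flat}
(i) A holomorphic bundle on $\Phi$ whose rational Chern classes vanish is a
successive extension of irreducible unitary flat bundles.

(ii) If $N\in\Pic^\tau(\Phi)$ and $c_1(N)\neq0$ in $H^2(\Phi,\Z)$, then
$H^1(\Phi,N)=0$.
\end{lemma}

\begin{proof}
In the K\"ahler case, all line bundles on $\Phi$ have degree zero, so all vector
bundles are semistable. A semistable bundle with vanishing rational Chern
classes on a compact K\"ahler manifold is filtered by subbundles with Hermitian
flat quotients \cite[Theorem 1.3]{LNZ}. This gives (i). The line bundles defined
by characters of the deck group of $(A\times A')^m\to\Phi$ come from the torus
$(A'/t)^m$, and are topologically trivial. The bundle $N$ in (ii) therefore
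pulls back to a non-trivial flat line bundle on $(A\times A')^m$, which has no
cohomology.

In the algebraic case, Lemma \ref{flop}, Grauert's theorem and induction on $m$
show that the bundle in (i) becomes trivial on $(Q^-)^m$. It is thus defined by
a representation of $(\Z/2)^m$. Part (ii) holds because $H^1((Q^-)^m,\cO)=0$.
\end{proof}

In both cases, the torsion subgroup of $H^2(F,\Z)$ is a non-zero elementary
abelian 2-group. Choose a line bundle $P$ of order two on $F$ and a homomorphism
$\vartheta:H^2(F,\Z)\to\mathbb F_2$ with $\vartheta c_1(P)=1$. For
$\ep\in\{\pm1\}^m$, let $P_\ep$ be the line bundle on $\Phi$ whose $i$-th factor
is $\cO$ if $\ep_i=1$, and $P$ if $\ep_i=-1$.

We write $K$ for topological $K^0$. The class $\eta=[P]-1$ satisfies
$\eta^2=-2\eta$, and $\eta^5=0$ because $\dim F\leq4$. Hence $16\eta=0$, and
\begin{equation}\label{sixteen}
16\,([P_\ep]-1)=0\quad\text{in }K(\Phi).
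\end{equation}
The K\"unneth sequence in $K$-theory is split exact \cite{At,Bo}, so
$K(F)^{\otimes m}$ is a subgroup of $K(\Phi)$. The map
\[K(F)\to\mathbb F_2e_{1}\oplus\mathbb F_2e_{-1},\qquad
\xi\mapsto(\mathrm{rk}\,\xi+\vartheta c_1(\xi))\,e_1+\vartheta c_1(\xi)\,e_{-1},\]
sends each line bundle to a basis vector. Its $m$-th tensor power is a
homomorphism
\[\theta:K(F)^{\otimes m}\to\bigoplus_\ep\mathbb F_2e_\ep,\qquad
\theta[P_\ep]=e_\ep.\]

\begin{proposition}\label{splitr}
Let $W$ be a connected projective manifold. Let $E$ be a holomorphic bundle of
rank $r=2^m$ on $\Phi\times W$ whose restrictions $E_w$ to $\Phi\times\{w\}$
have class $\sum_\ep[P_\ep]$ in $K(\Phi)$. Then
\[E\cong\bigoplus_\ep N_\ep\boxtimes L_\ep,\]
with $L_\ep\in\Pic(W)$, $N_\ep\in\Pic^\tau(\Phi)$ and $\theta[N_\ep]=e_\ep$.
\end{proposition}

\begin{proof}
An irreducible unitary flat bundle on $F$ has rank at most two. Rank two occurs
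only in the K\"ahler case, for bundles induced from a character of
$\pi_1(A\times A')$. Deforming the character to the trivial one shows that such
a bundle is topologically trivial, so it has class $2$. An irreducible unitary
flat bundle on $\Phi$ is an exterior product of irreducible ones on the factors.
Its class therefore lies in $K(F)^{\otimes m}$, and its image under $\theta$ is
a basis vector if it has rank one, and zero otherwise.

Apply Lemma \ref{flat}(i) to $E_w$. Since $\theta[E_w]$ is the sum of all $r$
basis vectors, the graded pieces are $r$ line bundles $N_\ep(w)$ with
$\theta[N_\ep(w)]=e_\ep$. Their Chern classes are distinct, so $E_w$ is their
direct sum by Lemma \ref{flat}(ii).

By semicontinuity, the set
\[\{(w,N)\in W\times\Pic^\tau(\Phi)\;:\;\theta[N]=e_\ep,\ \Hom(N,E_w)\neq0\}\]
is compact and analytic. It maps bijectively to $W$, so it is connected and
projective. Since $\Pic^\tau(\Phi)$ contains no curve, $N_\ep(w)$ is independent
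of $w$. Grauert's theorem and the evaluation maps now give the decomposition.
\end{proof}

\section{Existence theorems}

\subsection{Rank-2 bundles on elliptic fourfolds}

We can now prove our first main result.

\begin{theorem}\label{fourfold}
Let $R\subset\Z$ be recursively enumerable. There are a non-K\"ahler compact
fourfold $X$, which is an elliptic fibre bundle over a projective threefold, and
classes $c_1\in H^2(X,\Z)$ and $u,v\in H^4(X,\Z)$, with the following property:
a holomorphic rank-2 vector bundle $E$ on $X$ with
\[c_1(E)=c_1,\qquad c_2(E)=u+nv\]
exists if and only if $n\in R$. In particular, there is a compact complex
fourfold on which the set of Chern classes of holomorphic rank-2 bundles is not
recursive.
\end{theorem}

\begin{proof}
Let $X$ and $P$ be as in section \ref{sec:X}. Set $c_1=c_1(P)$, and define $u$
and $v$ by
\[u+nv=c_1(P)\cdot\pi^*\Gamma-\pi^*c(n).\]

Suppose that $n\in R$. Take a solution $x$ of $(A_n)$ in even integers, and set
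$D=\sum x_\alpha\Pi_\alpha+\Gamma$. By the linear equations,
$\sum x_\alpha\Pi_\alpha$ has degree zero on each $\gamma_l$, so its product
with $\Gamma$ vanishes. Lemma \ref{kill}(ii) and the quadratic equations give
\[\pi^*D^2=\pi^*\Big(\Gamma^2+\sum_j(x_{j3}^2-x_{j1}^2-x_{j2}^2)\Pi_{j3}^2\Big)
=\pi^*c(n).\]
Moreover, $c_1(P)\cdot\pi^*D=c_1(P)\cdot\pi^*\Gamma$, because the $x_\alpha$ are
even. The bundle
\[\pi^*\cO(D)\oplus\big(P\otimes\pi^*\cO(-D)\big)\]
therefore has the required Chern classes.

Conversely, suppose that $c_1(E)=c_1$, and that $c_2(E)=u+nv$ modulo torsion.
Apply Proposition \ref{split2} and put $\beta=c_1(N_1)$. We work in rational
cohomology, where the $L_\lambda$ have zero Chern class. The invariance of the
first summand and \eqref{gysin} give $\beta-\iota^*\beta\in\Q\,\omega$. Hence
\[\beta=g^*D+q\,\omega\]
for some $D\in H^2(Y,\Q)$ and $q\in\Q$. Write $D$ as in \eqref{D}. A general
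line in an exceptional plane, or a fibre of $\Gamma_l\to\gamma_l$, lifts
isomorphically to a curve in $Y'$ on which $\omega$ vanishes. The degrees of
$N_1$ on these lifts are $-x_\alpha$, $-y_l$ and $-z_l$, which are therefore
integers.

Since $c_1(E')=0$ rationally, we have
\[-\pi'^*\beta^2=c_2(E')=-\pi'^*g^*c(n).\]
By \eqref{gysin}, it follows that $g^*(D^2-c(n))\in\omega\cdot H^2(Y',\Q)$.
Lemma \ref{kill}(i) now gives $D^2\cdot U=c(n)\cdot U$ for every test class $U$.
By Lemmas \ref{decode} and \ref{systemA}, we conclude that $n\in R$.
\end{proof}

Taking products with projective spaces gives such examples in every dimension at
least four. A different product treats all ranks at once.

\begin{corollary}\label{ranks}
There is a compact complex sixfold on which, for each $r\geq2$, the set of Chern
classes of holomorphic bundles of rank $r$ is not recursive.
\end{corollary}

\begin{proof}
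Take $X$ as above, with $R$ non-recursive. Let $S$ be a K3 surface whose Picard
group is generated by a line bundle $\Lambda$ with $\Lambda^2=-4$. Then $S$
contains no curve, and $\Lambda^{\pm1}$ has no cohomology. On $X\times S$,
consider the total Chern class
\[(1+c_1+u+nv)\,(1+c_1(\Lambda))^{r-2}.\]
If $n\in R$, it is realised by a direct sum. Conversely, suppose that it is
realised by a bundle $E$ of rank $r$.

Filter the restriction $E_x$ to $\{x\}\times S$ so that the quotients
$\mathcal G$ are torsion-free and have no subsheaves of intermediate rank. Let
$N$ be $\cO$ or $\Lambda$. By Serre duality, $\chi(N,\mathcal G)\leq0$ unless
$\mathcal G$ is a subsheaf of finite colength $\ell$ in $N$, in which case
$\chi(N,\mathcal G)=2-\ell$. But $\chi(\cO,E_x)=4$ and
$\chi(\Lambda,E_x)=2(r-2)$. So the quotients are two copies of $\cO$ and $r-2$
copies of $\Lambda$, and all extensions between them split. By Grauert's
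theorem, $E=V\oplus(V'\boxtimes\Lambda)$ for bundles $V,V'$ on $X$ of ranks $2$
and $r-2$.

Comparing Chern characters gives $c_2(V)=u+nv$ modulo torsion. Comparing $c_1$,
and the component of $c_2$ in $H^2(X,\Z)\otimes H^2(S,\Z)$, gives
\[c_1(V)+c_1(V')=c_1,\qquad (r-2)c_1(V)+(r-3)c_1(V')=(r-2)c_1.\]
Thus $c_1(V)=c_1$, and the proof of Theorem \ref{fourfold} shows that $n\in R$.
\end{proof}

\subsection{K\"ahler manifolds and complete varieties}

If $r\geq\dim_\C X$, then topological bundles of rank $r$ on $X$ correspond
bijectively to elements of rank $r$ in the finitely generated group $K(X)$. In
this range, a topological bundle is therefore specified by finitely many
integers.

\begin{theorem}\label{kahler}
Let $R\subset\Z$ be recursively enumerable. There are a compact complex manifold
$X$ and topological vector bundles $V_n$ on $X$, all of the same rank
$r\geq\dim X$, such that $[V_n]\in K(X)$ is an affine function of $n\in\Z$, and
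$V_n$ admits a holomorphic structure if and only if $n\in R$. The manifold $X$
can be chosen to be

(i) K\"ahler, or

(ii) a smooth complete algebraic variety defined over a number field.

\noindent In particular, in each of these classes there is a manifold on which
the existence problem is undecidable.
\end{theorem}

In case (ii), holomorphic and algebraic bundles are the same, so the theorem
also applies to the algebraisability of topological bundles.

\begin{proof}
Take the system $(B_n)$ of Lemma \ref{systemB}. Put $r=2^m$ and
$\one=(1,\dots,1)\in\{\pm1\}^m$. For $a\in\Z^m$, let $\cO(a)$ denote the line
bundle of multidegree $a$ on $(\PP^1)^m$, as well as its pullbacks.

To the $k$-th equation of $(B_n)$, we attach a variety $Z_k$ with a map to
$(\PP^1)^m$, a subset $J_k\subset\{\pm1\}^m$, and a class $\xi_k\in K(Z_k)$ of
rank $|J_k|$, as follows.
\begin{itemize}
\item For $\sum d_ia_i=e+e'n$, let $Z_k=\PP^1$, mapped with degrees $d_i$. Set
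$J_k=\{\one\}$ and $\xi_k=[\cO_{\PP^1}(e+e'n)]$.
\item For $a_ia_j+a_ja_l+a_la_i=0$, let $Z_k$ be a smooth surface of degree
$(1,1,1)$ in the factors $i,j,l$, the other coordinates being constant. Set
$J_k=\{\one,-\one\}$ and $\xi_k=2$.
\end{itemize}
In the second case, $c_1(\cO(a))^2\cdot Z_k=2(a_ia_j+a_ja_l+a_la_i)$. In both
cases, $K(Z_k)$ is torsion-free, and $\xi_k$ is affine in $n$.

Embed the $Z_k$ disjointly in $\PP^6$, and hence in $\PP^6\times(\PP^1)^m$. Let
$W$ be the blow-up of this product along the $Z_k$, with exceptional divisors
$i_k:G_k\to W$. All these choices can be made over $\Q$. We set
\[X=\Phi\times W,\qquad\Phi=F^m,\]
where $F$ is the manifold of section \ref{sec:F} for the case (i) or (ii). Then
$\dim X\leq5m+6\leq r$. The cohomology of $W$ is torsion-free and concentrated
in even degrees, so $K(X)=K(\Phi)\otimes K(W)$. Define
\[G_\ep=\sum_{k\,:\,\ep\in J_k}G_k,\qquad
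w_n=r+\sum_k i_{k*}\big(\cO(G_k)\otimes\xi_k\big)\in K(W),\]
and let $V_n$ be the topological bundle of rank $r$ with class
\begin{equation}\label{Vn}
[V_n]=\sum_\ep([P_\ep]-1)\otimes[\cO(G_\ep)]+1\otimes w_n.
\end{equation}

Suppose that $n\in R$, and let $a\in16\Z^m$ solve $(B_n)$. Write
$\ep a=(\ep_ia_i)_i$, and set
\[L_\ep=\cO(\ep a)\otimes\cO(G_\ep),\qquad E=\bigoplus_\ep P_\ep\boxtimes L_\ep.\]
On $\PP^1$, we have $[\cO(d)]=1+d\,[\mathrm{pt}]$. It follows that
$\sum_\ep[\cO(\ep a)]=r$, and that $[\cO(\ep a)]\equiv1$ modulo $16$. Since the
$G_k$ are disjoint,
\[\sum_\ep[L_\ep]=r+\sum_k([\cO(G_k)]-1)\sum_{\ep\in J_k}[\cO(\ep a)].\]
The $k$-th equation of $(B_n)$ says that the inner sum restricts to $\xi_k$ on
$Z_k$. So $\sum[L_\ep]=w_n$, by the projection formula. By \eqref{sixteen}, we
also have
\[([P_\ep]-1)\otimes[L_\ep]=([P_\ep]-1)\otimes[\cO(G_\ep)].\]
Hence $[E]=[V_n]$, and $E$ is a holomorphic structure on $V_n$.

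Conversely, let $E$ be any holomorphic structure on $V_n$. Its restriction to
$\Phi\times\{w\}$ has class $\sum[P_\ep]$. Proposition \ref{splitr} therefore
gives $E=\bigoplus N_\ep\boxtimes L_\ep$ with $\theta[N_\ep]=e_\ep$. Restricting
to a copy of $W$, we obtain
\begin{equation}\label{sumL}
\sum_\ep[L_\ep]=w_n.
\end{equation}
Next, apply $\theta\otimes c_1$ to \eqref{Vn}. Since $c_1(w_n)=\sum_\ep G_\ep$,
this gives
\begin{equation}\label{parity}
c_1(L_\ep)\equiv G_\ep\pmod2\qquad\text{for every }\ep.
\end{equation}
Write
\[L_\ep=\cO_{\PP^6}(h_\ep)\otimes\cO(a^\ep)\otimes
\cO\Big(\sum_kx_{k\ep}G_k\Big),\qquad a^\ep\in\Z^m.\]
We restrict \eqref{sumL} to three kinds of subvarieties of $W$.

A general copy of $\PP^6$ misses the $G_k$. Taking $ch_2$ on it gives
$\sum h_\ep^2=0$, so all the $h_\ep$ vanish.

A fibre of $G_k\to Z_k$ is a projective space of dimension at least two, on
which $w_n$ restricts to $r+|J_k|([\cO(-1)]-1)$. Hence
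\[\sum_\ep x_{k\ep}=\sum_\ep x_{k\ep}^2=|J_k|,\]
so each $x_{k\ep}$ is $0$ or $1$. Together with \eqref{parity}, this shows that
$L_\ep=\cO(a^\ep)\otimes\cO(G_\ep)$.

Finally, on $G_k$ itself, \eqref{sumL} reads
\[\sum_\ep[\cO(a^\ep)]+([\cO(G_k)]-1)\sum_{\ep\in J_k}[\cO(a^\ep)]
=r+([\cO(G_k)]-1)\,\xi_k.\]
By the projective bundle theorem, $1$ and $[\cO(G_k)]$ are linearly independent
over $K(Z_k)$. Therefore
\[\sum_{\ep\in J_k}[\cO(a^\ep)|_{Z_k}]=\xi_k.\]
If $Z_k$ is a curve, taking degrees shows that $a^{\one}$ satisfies the $k$-th
equation. If $Z_k$ is a surface, the first Chern classes of $\cO(a^{\one})$ and
$\cO(a^{-\one})$ on $Z_k$ are opposite, and their squares have sum zero. So each
square is zero, and $a^{\one}$ again satisfies the $k$-th equation. Thus
$a^{\one}$ is an integer solution of $(B_n)$, and $n\in R$.
\end{proof}

\end{document}
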